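# CHARACTERS OF GL(∞, R) AND HARMONIC ANALYSIS ON THE INFINITE P-ADIC GENERAL LINEAR GROUP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Skudlarek [Sk] classified the indecomposable characters of $\mathrm{GL}(\infty,R)$ when $R$ is a finite field, and infinite fields are covered by the work of Kirillov [Ki]. We solve this classification problem for every associative unital ring $R$. Each indecomposable character is the reciprocal of the size of the image of $g-1$ on an $R$-module, twisted by a character of a relative $K_1$-group. This gives explicit lists for $\mathrm{SL}(\infty,\mathbb Z)$ and $\mathrm{GL}(\infty,\mathbb Z_p)$. We then solve the problem of harmonic analysis for the $p$-adic analogues of Olshanski's characters of the infinite unitary group. Both proofs attach an invariant random matrix to a character, and the spectral measures are found from a Markov chain governing its singular numbers.

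## 1. Introduction

### 1.1 Background and history of the problem

The character theory of an inductive limit group is usually developed in two stages. One first lists the indecomposable characters, as was done for the infinite symmetric group in [Th] and for the infinite unitary group in [Vo], [VK]. One then decomposes the characters that replace the regular one, as in [KOV], [Ol], [BO]. We carry out the first stage for $\mathrm{GL}(\infty,R)$ over an arbitrary ring, and both stages for $\mathrm{GL}(\infty,\mathbb Z_p)$.

Over infinite fields the classification follows from [Ki]. Over finite fields it was obtained in 1976 by Skudlarek [Sk], whose theorem is a main input in the recent classification of invariant random subgroups by Atar and Levit [AL]. As far as we know, the problem has remained open for rings as simple as $\mathbb Z/4$, $\mathbb Z_p$ and $\mathbb Z$. Neretin [Ne] solved a different problem, the classification of the unitary representations of a completion of $\mathrm{GL}(\infty,\mathbb Z_p)$.

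In finite rank, Bekka [Be] treated $\mathrm{SL}(d,\mathbb Z)$ for $d\ge3$, see also [PT]. Lavi and Levit [LL] treated the elementary groups over commutative Noetherian rings, for $d\ge 3$ above the stable range. These theorems reduce the problem to finite-dimensional representations, such as those of $\mathrm{SL}(d,\mathbb Z/p^k)$. The latter are not known explicitly in general, so there are no formulae in which to let $d\to\infty$. Lavi and Levit ask what happens for noncommutative rings, without the stable range condition, and for groups larger than the elementary one. Our theorem has none of these three restrictions, but it concerns $d=\infty$ only.

Our proof of the decomposition theorem follows the work of Assiotis [As] on the $p$-adic Hua measures. There the ergodic decomposition is read off from the singular numbers of an invariant random matrix, using the classification of Bufetov and Qiu [BQ]; see [VP] for another proof. The singular numbers are encoded by a Markov chain, going back to Fulman [Fu] and Evans [Ev], whose kernel does not depend on the size of the matrix. Thus only the initial law has to be followed to the limit.

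For the classification, we restrict a character to the block unipotent matrices, where it is the Fourier transform of an invariant random matrix. Restriction to abelian unipotent subgroups is a familiar device from Howe's theory of rank and from [Be], [LL]. The new point is that in infinite rank this random matrix determines the modulus of an indecomposable character on the whole group, and the remaining phase is a homomorphism. For the $p$-adic analogues of Olshanski's characters, we find that the random matrix is governed by the same Markov kernel as in [As].

### 1.2 Preliminaries

Let $R$ be an associative ring with $1$. Let $\mathrm{GL}(\infty,R)$ be the union of the groups $\mathrm{GL}(n,R)$ under $g\mapsto g\oplus1$, and let $\mathrm{EL}(\infty,R)$ be the subgroup generated by the elementary matrices. Throughout, $\Gamma$ is a discrete group with
$$\mathrm{EL}(\infty,R)\subset\Gamma\subset\mathrm{GL}(\infty,R).$$
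By Whitehead's lemma, $h\oplus h^{-1}\in \mathrm{EL}(\infty,R)$ for $h\in\mathrm{GL}(n,R)$. On $\mathrm{GL}(n,R)$, conjugation by $h\oplus h^{-1}$ agrees with conjugation by $h$. So $\Gamma$ is normal, and elements of $\Gamma$ which are conjugate in $\mathrm{GL}(\infty,R)$ are conjugate in $\Gamma$.

A *character* of $\Gamma$ is a positive definite class function $\chi$ with $\chi(1)=1$. It is *indecomposable* if it is an extreme point of the set of characters. Every character can be written as $\chi=\tau\circ\rho$, where $\rho$ is a unitary representation generating a von Neumann algebra $\mathcal A$ with a faithful normal tracial state $\tau$. The character is indecomposable exactly when $\mathcal A$ is a factor, see [BH, Chapter 11]. We let $\mathcal A$ act on $L^2(\mathcal A,\tau)$ by left multiplication and write $\|a\|_2^2=\tau(a^*a)$.

For a two-sided ideal $I$, put $\Gamma(I)=\{g\in\Gamma:g\equiv1\bmod I\}$. Let $\Omega(I)$ be the group of homomorphisms from $\Gamma(I)$ to the unit circle which are invariant under conjugation by $\Gamma$. By [Ba], $[\Gamma,\Gamma(I)]$ is the relative elementary group $E(R,I)$. So $\Omega(I)$ is the dual of the subgroup $\Gamma(I)/E(R,I)$ of $K_1(R,I)$.

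### 1.3 Characters attached to modules

**Definition 1.1.** Let $M$ be a left $R$-module. An $n\times m$ matrix $X$ over $R$ gives an additive map $M^m\to M^n$. With the convention $1/\infty=0$, put
$$\phi_M(X)=\frac1{\#(XM^m)},\qquad I_M=\{r\in R: rM\text{ is finite}\}.$$
Then $I_M$ is a two-sided ideal, and $\phi_M(X)>0$ exactly when all entries of $X$ lie in $I_M$. For $\omega\in\Omega(I_M)$ define
$$\chi_{M,\omega}(g)=\begin{cases}\omega(g)\,\phi_M(g-1),&g\in\Gamma(I_M),\\0,&\text{otherwise.}\end{cases}$$

**Definition 1.2.** For a finite set $F\subset I_M$, let $M_F$ be the finite group $\{(rv)_{r\in F}:v\in M\}$. We write $M\sim M'$ if $I_M=I_{M'}=I$ and there is an isomorphism of abelian groups $IM\to IM'$ which, applied coordinatewise, maps $M_F$ onto $M'_F$ for every finite $F\subset I$.

For finite modules, $\sim$ is isomorphism of modules, as one sees by taking $F=\{1,r\}$.

When $R=\mathbb Z_p$, we consider sequences of integers $\mathbf k=(k_1\ge k_2\ge\cdots\ge0)$ and write
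$$k_\infty=\lim_j k_j,\qquad M_{\mathbf k}=\bigoplus_{j\ge1}\mathbb Z/p^{k_j},\qquad \chi_{\mathbf k}(g)=\phi_{M_{\mathbf k}}(g-1).$$
A character of $\mathrm{GL}(\infty,\mathbb Z_p)$ is called continuous if it is continuous on every $\mathrm{GL}(N,\mathbb Z_p)$.

### 1.4 The $p$-adic analogue of Olshanski's characters

The characters in [Ol] are matrix coefficients of the function obtained by applying a quasi-character of $\mathbb C^\times$ to $\det(1+U)$, for unitary $U$. We make the corresponding construction over $\mathbb Q_p$.

Put $q=1/p$ and $(a)_n=\prod_{j=0}^{n-1}(1-aq^j)$. Let $\theta:\mathbb Q_p^\times\to\mathbb C^\times$ be a continuous homomorphism with
$$|\theta(x)|^2=|x|_p^s,\qquad s>-1,$$
and set $\theta(0)=0$. If $\theta$ is trivial on $\mathbb Z_p^\times$, we put $c=0$ and write $\theta=|\cdot|_p^z$, so that $s=2\operatorname{Re}z$. Otherwise $c$ is the least positive integer such that $\theta$ is trivial on $1+p^c\mathbb Z_p$.

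For $B$ Haar distributed on $\mathrm{Mat}(N,\mathbb Z_p)$ we have the classical formula [Ig]
$$\mathbb E|\det B|_p^w=\frac{(q)_N}{(q^{1+w})_N},\qquad \operatorname{Re}w>-1.\tag{1}$$
So the class function $f_N(h)=\theta(\det(1-h))$ is square integrable on $\mathrm{GL}(N,\mathbb Z_p)$.

**Definition 1.3.** Define a character of $\mathrm{GL}(N,\mathbb Z_p)$ by
$$\chi^\theta_N(g)=\frac1{\|f_N\|^2}\int_{\mathrm{GL}(N,\mathbb Z_p)}f_N(g^{-1}h)\overline{f_N(h)}\,dh .$$

**Definition 1.4.** On the non-negative integers define
$$\mathsf P^{(s)}(x,y)=\frac{q^{y^2+sy}(q)_x(q^{1+s})_x}{(q)_{x-y}(q)_y(q^{1+s})_y}\quad(0\le y\le x),$$
with $\mathsf P^{(s)}(x,y)=0$ for $y>x$, and
$$\pi_\theta(x)=\frac{(q^{1+s})_\infty}{(q)_x(q^{1+s})_x}\times\begin{cases}q^x\,|(q^z)_x|^2\,(q)_\infty/|(q^{1+z})_\infty|^2,&c=0,\\ q^{x^2+sx},&c\ge1.\end{cases}$$

It is known that $\mathsf P^{(s)}$ is a Markov kernel and that $\pi_\theta$ is a probability measure for $c\ge1$, see [Fu], [As]. For $c=0$ the latter is shown in Section 4. The chain is non-increasing and $\mathsf P^{(s)}(x,x)=q^{x^2+sx}<1$ for $x\ge1$, so it is almost surely absorbed at $0$.

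### 1.5 Main results

**Theorem 1.5.** Let $R$ be any associative unital ring and let $\mathrm{EL}(\infty,R)\subset\Gamma\subset\mathrm{GL}(\infty,R)$. The indecomposable characters of $\Gamma$ are exactly the functions $\chi_{M,\omega}$, where $M$ is a left $R$-module and $\omega\in\Omega(I_M)$. Moreover, $\chi_{M,\omega}=\chi_{M',\omega'}$ if and only if $M\sim M'$ and $\omega=\omega'$.

**Corollary 1.6.**

1. The indecomposable characters of $\mathrm{SL}(\infty,\mathbb Z)$ are the delta function at the identity and the pairwise distinct functions
$$g\mapsto\frac{\mathbf 1(g\equiv1\bmod d)}{\#\big((g-1)A^n\big)},\qquad g\in \mathrm{SL}(n,\mathbb Z).$$
Here $d\ge1$, and $A$ runs over the isomorphism classes of finite abelian groups with no nonzero direct summand killed by $d$.
2. The continuous indecomposable characters of $\mathrm{GL}(\infty,\mathbb Z_p)$ are the functions $\eta(\det g)\chi_{\mathbf k}(g)$, where $\eta$ is a continuous unitary character of $\mathbb Z_p^\times$. Two of them coincide exactly when they have the same $\mathbf k$ and the same restriction of $\eta$ to the units congruent to $1$ modulo $p^{k_\infty}$.

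For a partition $\lambda$, let $\lambda'$ be its conjugate and let $c+\lambda=(c+\lambda_1,c+\lambda_2,\dots)$.

**Theorem 1.7.** For every $g\in\mathrm{GL}(\infty,\mathbb Z_p)$ the limit $\chi^\theta(g)=\lim_{N}\chi_N^\theta(g)$ exists. Its decomposition into indecomposable characters is
$$\chi^\theta=\sum_\lambda\nu_\theta(\lambda)\,\chi_{c+\lambda},\qquad \nu_\theta(\lambda)=\pi_\theta(\lambda'_1)\prod_{i\ge1}\mathsf P^{(s)}(\lambda'_i,\lambda'_{i+1}).$$
In other words, under the spectral measure the column lengths of $\lambda$ form a Markov chain with initial law $\pi_\theta$ and kernel $\mathsf P^{(s)}$.

**Remark 1.8.** If $R$ is a finite field, then $M$ is determined by its dimension and we recover [Sk]. If $R$ is an algebra over an infinite field, then a finite $rM$ is zero, so the indecomposable characters are the elements of the groups $\Omega(I)$ extended by zero. In general $\omega$ need not be a function of the determinant. For rings of integers of totally imaginary number fields, it can be one of the power residue symbols of [BMS].

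**Remark 1.9.** For $c\ge1$, $\nu_\theta$ is the Hall–Littlewood measure that decomposes the $p$-adic Hua measure in [As]. For $c=0$ it is that measure reweighted by $\prod_{j=0}^{\lambda_1'-1}|1-p^{z+j}|^2$ and normalized. This factor plays the role of the product over contents in the $z$-measures of [KOV].

### 1.6 Further directions

**Other classical groups.** Over finite fields of odd characteristic their characters are known [LP]. Over general rings we expect Weil representations to enter the answer.

**Invariant random subgroups.** Corollary 1.6 lists the extreme points among the characters of $\mathrm{SL}(\infty,\mathbb Z)$. It would be interesting to use it, as [Sk] is used in [AL], to classify the invariant random subgroups of this group.

## 2. The invariant random matrix of a character

This section determines the restriction of an indecomposable character to block unipotent matrices. We start with the multiplicativity criterion of Thoma and Voiculescu, and include its standard proof.

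**Lemma 2.1.** A character $\chi$ is indecomposable if and only if $\chi(g\oplus h)=\chi(g)\chi(h)$ for all $g,h\in\Gamma$.

*Proof.* Let $g,h$ have sizes $n,m$, and put $h_k=1_{n+km}\oplus h$. Then $h_k$ is conjugate to $h$, and $gh_k$ is conjugate to $g\oplus h$.

Any weak cluster point of $\rho(h_k)$ commutes with $\rho(\Gamma)$. If $\mathcal A$ is a factor, it is therefore the scalar $\chi(h)$. Hence $\chi(g\oplus h)=\tau(\rho(g)\rho(h_k))$ equals $\chi(g)\chi(h)$.

Conversely, if $\chi$ is multiplicative, the bounded vectors $\rho(h_k)-\chi(h)$ are pairwise orthogonal in $L^2(\mathcal A,\tau)$. So they tend weakly to zero. For $a$ in the centre of $\mathcal A$ we get
$$\tau(a\rho(h))=\tau(a\rho(h_k))\longrightarrow\tau(a)\chi(h).$$
Thus $a-\tau(a)$ is orthogonal to $\rho(\Gamma)$, and $a$ is a scalar. ∎

Let $L$ be the left $R$-module of finitely supported rows $(r_1,r_2,\dots)$. We regard elements of $L^m$ as matrices with $m$ rows. For a matrix $X$ with $n$ rows and a character $\chi$, put
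$$u(X)=\begin{pmatrix}1_n&X\\0&1\end{pmatrix}\in\mathrm{EL}(\infty,R),\qquad\phi(X)=\chi(u(X)).$$
Conjugation by permutation matrices shows that zero rows and columns do not affect $\phi$. Conjugation by $a\oplus b^{-1}$ shows that $\phi(aXb)=\phi(X)$ for invertible $a,b$. In particular:

$(\ast)$ *The value $\phi(X)$ is unchanged if we delete a row that is a left linear combination of the other rows, or a column that is a right linear combination of the other columns.*

Since $u(X\oplus X')$ is conjugate to $u(X)\oplus u(X')$, Lemma 2.1 gives
$$\phi(X\oplus X')=\phi(X)\phi(X')\quad\text{if $\chi$ is indecomposable.}\tag{2}$$

Let $X$ be $n\times m$. For $N\ge n$, let $X_N$ be $X$ padded with zero rows to height $N$. The abelian groups
$$U_{X,N}=\{u(X_NY):Y\in L^m\}$$
decrease with $N$. Let $Q_{X,N}\in\mathcal A$ be the projection onto the vectors fixed by $\rho(U_{X,N})$. By the mean ergodic theorem, applied to the vector $1$, it is a $\|\cdot\|_2$-limit of convex combinations of elements of $\rho(U_{X,N})$.

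**Lemma 2.2.** The projection $Q_X=Q_{X,N}$ does not depend on $N$. Moreover:

1. $\tau(Q_X)=\phi(X)$.
2. $Q_X\le Q_{XC}$ for every matrix $C$ with $m$ rows.
3. $\rho(h)Q_X\rho(h)^{-1}=Q_{hX_N}$ for $h\in\Gamma\cap\mathrm{GL}(N,R)$.

*Proof.* Take a convex combination $a=\sum_it_i\,\rho(u(X_NY_i))$ with $\|a-Q_{X,N}\|_2<\varepsilon$. Let $Y$ consist of the block $1_m$, placed to the right of all nonzero columns of the $Y_i$, and put $v=u(X_NY)$. By $(\ast)$,
$$\tau(a\rho(v))=\sum_it_i\,\phi\big(X_N(Y_i+Y)\big)=\phi(X).$$
Since $Q_{X,N}\rho(v)=Q_{X,N}$, we get $|\tau(Q_{X,N})-\phi(X)|<\varepsilon$. So $\tau(Q_{X,N})=\phi(X)$ for all $N$. The projections increase with $N$ and $\tau$ is faithful, so they coincide.

Item 2 follows from $U_{XC,N}\subset U_{X,N}$. Item 3 follows from $h\,u(X_NY)\,h^{-1}=u(hX_NY)$. ∎

The next proposition resembles the description of the decomposition measure by singular numbers in [As]. For $p$-adic matrices it is close to [BQ], and for $R=\mathbb Z$ it is close to the classification of characteristic random subgroups in [BGK].

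**Proposition 2.3.** Let $R$ be countable and let $\chi$ be any character. There is a random submodule $\mathbf S\subset L$ such that $\phi(X)=\mathbb E\,\phi_{L/\mathbf S}(X)$ for all $X$.

*Proof.* The function $\phi$ is positive definite on the additive group of finitely supported $\mathbb N\times\mathbb N$ matrices. By Bochner's theorem it is the Fourier transform of an infinite random matrix $\mathbf Z$ with entries in the compact dual group $\widehat R$.

The rows of $\mathbf Z$ are exchangeable. By de Finetti's theorem they are conditionally independent with a common random law. Let $\mathbf f:L\to\mathbb C$ be the Fourier transform of this law. If $X$ has rows $x_1,\dots,x_n$, then
$$\phi(X)=\mathbb E\prod_i\mathbf f(x_i).$$
Apply $(\ast)$ to the matrices with rows $(x,-x,x,-x)$, $(x,-x)$ and $(x)$. This gives
$$\mathbb E|\mathbf f(x)|^4=\mathbb E|\mathbf f(x)|^2=\mathbb E\,\mathbf f(x).$$
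As $|\mathbf f|\le1$, the first equality forces $|\mathbf f(x)|\in\{0,1\}$ almost surely. The second then forces $\mathbf f(x)\in\{0,1\}$.

Put $\mathbf S=\{x:\mathbf f(x)=1\}$, so that $\phi(X)$ is the probability that all rows of $X$ lie in $\mathbf S$. We have $0\in\mathbf S$, and $(\ast)$ gives
$$\mathbb P(x,\,y,\,rx+y\in\mathbf S)=\mathbb P(x,y\in\mathbf S).$$
By countability, $\mathbf S$ is almost surely a submodule.

Now fix an $n\times m$ matrix $X$. Let $\mathbf H$ be the kernel of the map $L^m\to(L/\mathbf S)^n$, $Y\mapsto XY$. Its index is $\#\big(X(L/\mathbf S)^m\big)$. Let $(T_k)$ be a Følner sequence in the abelian group $L^m$. By Lemma 2.2 and the mean ergodic theorem,
$$\phi(X)=\tau(Q_X)=\lim_k\frac1{\#T_k}\sum_{Y\in T_k}\phi(XY)=\lim_k\mathbb E\,\frac{\#(T_k\cap\mathbf H)}{\#T_k}.$$
Along a Følner sequence, any two cosets of a subgroup have asymptotically equal density. So the last ratio tends to the reciprocal of the index of $\mathbf H$, and dominated convergence finishes the proof. ∎

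The submodule $\mathbf S$ is the kernel of $\mathbf Z$. For $R=\mathbb Z/p^k$, the module $L/\mathbf S$ is thus the column span of $\mathbf Z$, which is what singular numbers describe.

**Proposition 2.4.** Let $R$ be arbitrary and let $\chi$ be indecomposable. Then $\phi=\phi_M$ for some left $R$-module $M$.

*Proof.* First let $R$ be countable. Every module satisfies $\phi_M(X\oplus X)=\phi_M(X)^2$. So (2) and Proposition 2.3 show that $\phi_{L/\mathbf S}(X)$ has mean $\phi(X)$ and variance zero. There are countably many $X$, so almost every realization of $L/\mathbf S$ works.

In general, let $R_0$ range over the countable unital subrings of $R$. The restriction of $\chi$ to $\mathrm{EL}(\infty,R_0)$ is indecomposable by Lemma 2.1, so it gives an $R_0$-module $M(R_0)$. Choose an ultrafilter on the set of these subrings which contains $\{R_0:r\in R_0\}$ for each $r\in R$. The ultraproduct $M$ of the $M(R_0)$ is an $R$-module.

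The group $XM^m$ is the ultraproduct of the groups $XM(R_0)^m$, taken over the $R_0$ containing the entries of $X$. These groups all have $1/\phi(X)$ elements if $\phi(X)>0$, and they are all infinite otherwise. The same therefore holds for $XM^m$. ∎

## 3. Proof of the classification

We now pass from block unipotent matrices to the whole group. The first lemma is an averaging argument of the kind used in [Be], [PT].

**Lemma 3.1.** For every character $\chi$ and every $g\in\Gamma$, we have $\chi(g)=\tau(\rho(g)Q_{g-1})$.

*Proof.* Let $g$ have size $n$. For $Y\in L^n$,
$$u(Y)^{-1}\,g\,u(Y)=u\big((g-1)Y\big)\,g.$$
So $\tau(a\rho(g))=\chi(g)$ for every $a$ in the convex hull of $\rho(U_{g-1,n})$. Let $a$ tend to $Q_{g-1}$. ∎

**Lemma 3.2.** Let $X$ be $n\times m$ and let $Y$ be $m\times n$, with $YX=0$. Then $1+XY\in\Gamma$ and $\rho(1+XY)Q_X=Q_X$.

*Proof.* Put $v=u(X)$ and $h=\begin{pmatrix}1_n&0\\Y&1_m\end{pmatrix}$. Then $\rho(v)Q_X=Q_X$. Since $hX_{n+m}=X_{n+m}$, Lemma 2.2 shows that $\rho(h)$ commutes with $Q_X$. Hence $\rho(vhv^{-1}h^{-1})Q_X=Q_X$. Finally,
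$$vh\cdot v^{-1}h^{-1}=\begin{pmatrix}1+XY&X\\Y&1\end{pmatrix}\begin{pmatrix}1+XY&-X\\-Y&1\end{pmatrix}=(1+XY)\oplus1_m.\qquad∎$$

The following identity is the central step.

**Proposition 3.3.** If $\chi$ is indecomposable, then $|\chi(g)|=\phi(g-1)$ for all $g\in\Gamma$.

*Proof.* Put $X=g-1$ and $\tilde X=X\oplus X$. As $X$ commutes with $g$, direct multiplication gives the following form of Whitehead's identity:
$$\begin{pmatrix}g&0\\0&g^{-1}\end{pmatrix}=\begin{pmatrix}1&0\\-Xg^{-1}&1\end{pmatrix}\begin{pmatrix}1+X&-X\\X&1-X\end{pmatrix}\begin{pmatrix}1&Xg^{-1}\\0&1\end{pmatrix}.$$
The three factors are
$$1+\binom0X\begin{pmatrix}-g^{-1}&0\end{pmatrix},\qquad1+\binom XX\begin{pmatrix}1&-1\end{pmatrix},\qquad1+\binom X0\begin{pmatrix}0&g^{-1}\end{pmatrix}.$$
Each has the form $1+X'Y'$, with $Y'X'=0$ and $X'=\tilde XC$ for some $C$. By Lemma 2.2 we have $Q_{\tilde X}\le Q_{X'}$. So by Lemma 3.2 each factor acts trivially on the range of $Q_{\tilde X}$, and
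$$\rho(g\oplus g^{-1})Q_{\tilde X}=Q_{\tilde X}.$$

Next, $(g\oplus g^{-1})-1=\tilde X\cdot\big(1\oplus(-g^{-1})\big)$. The second factor is invertible, so this matrix has the same projection as $\tilde X$. Lemmas 2.1, 3.1 and 2.2, together with (2), now give
$$|\chi(g)|^2=\chi(g\oplus g^{-1})=\tau(Q_{\tilde X})=\phi(X\oplus X)=\phi(X)^2.$$
Since $\phi(X)=\tau(Q_X)\ge0$, the claim follows. ∎

*Proof of Theorem 1.5.* Let $\chi$ be indecomposable, and take $M$ from Proposition 2.4. By Proposition 3.3, $\chi$ vanishes outside $\Gamma(I_M)$. On $\Gamma(I_M)$, the function $\omega(g)=\chi(g)/\phi_M(g-1)$ has modulus one and is invariant under conjugation by $\Gamma$. By Lemma 3.1,
$$\|\rho(g)Q_{g-1}-\omega(g)Q_{g-1}\|_2^2=2\phi(g-1)-2\operatorname{Re}\big(\overline{\omega(g)}\chi(g)\big)=0.$$
So $\rho(g)$ acts on the range of $Q_{g-1}$ as the scalar $\omega(g)$.

Take $g,h\in\Gamma(I_M)$ of the same size, and let $X=\begin{pmatrix}g-1&h-1\end{pmatrix}$. The entries of $X$ lie in $I_M$, so $\tau(Q_X)=\phi_M(X)>0$. Each of the matrices
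$$g-1,\qquad h-1,\qquad gh-1=(g-1)h+(h-1)$$
has the form $XC$. Thus $g$, $h$ and $gh$ act on the nonzero range of $Q_X$ as $\omega(g)$, $\omega(h)$ and $\omega(gh)$. Hence $\omega$ is a homomorphism, and $\chi=\chi_{M,\omega}$.

Conversely, let $M$ and $\omega$ be given. The group $\Gamma$ acts on the discrete group $V=\bigoplus_{\mathbb N}M$ and on its compact dual. An element of the dual is fixed by $g$ exactly when it is trivial on $(g-1)V$. For a Haar distributed element this has probability $\phi_M(g-1)$. So the class function $g\mapsto\phi_M(g-1)$ is an average of indicator functions of subgroups, and is positive definite.

The extension of $\omega$ by zero is also a positive definite class function. The product $\chi_{M,\omega}$ is therefore a character. It is multiplicative, so it is indecomposable by Lemma 2.1.

Finally, $|\chi_{M,\omega}(u(X))|=\phi_M(X)$. Hence $\chi_{M,\omega}=\chi_{M',\omega'}$ if and only if $\phi_M=\phi_{M'}$ and $\omega=\omega'$. Proposition 5.1 in the Appendix shows that $\phi_M=\phi_{M'}$ is equivalent to $M\sim M'$. ∎

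*Proof of Corollary 1.6.* For $R=\mathbb Z$ and $R=\mathbb Z_p$, and for every ideal $I$, the group $E(R,I)$ consists of all matrices of determinant one congruent to $1$ modulo $I$, see [BMS] and [Ba]. So $\omega$ factors through the determinant.

In item 1, this makes $\omega$ trivial. Write $I_M=d\mathbb Z$. If $d=0$, we get the delta function. If $d\ge1$, then $dM$ is finite, so $M$ has bounded exponent. By Prüfer's theorem it is a direct sum of cyclic groups of prime power order. The summands not killed by $d$ form a finite group $A$, and the others do not contribute to $(g-1)M^n$ when $g\equiv1\bmod d$.

Every pair $(d,A)$ arises, from $M=A\oplus\bigoplus_{\mathbb N}\mathbb Z/d$. By Theorem 1.5 the character determines $d$ and the group $I_MM=dA$. These determine $A$.

In item 2, continuity gives $|\chi(u(p^a))|=1/\#(p^aM)\to1$ as $a\to\infty$. So $p^aM=0$ for some $a$, and $I_M=p^e\mathbb Z_p$ for some $e$. As above, $\phi_M=\phi_{M_{\mathbf k}}$ for a unique $\mathbf k$, and $k_\infty=e$. The character is then continuous exactly when $\omega$ comes from a continuous character of the units congruent to $1$ modulo $p^e$. Any such character extends to $\mathbb Z_p^\times$. ∎

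Extremality in item 2 may equally be taken among continuous characters. Indeed, if $\chi=t\chi_1+(1-t)\chi_2$ with $0<t<1$, then $t(1-\operatorname{Re}\chi_1)\le1-\operatorname{Re}\chi$, so $\chi_1$ is continuous whenever $\chi$ is.

## 4. Proof of the decomposition theorem

We identify the invariant random matrix behind $\chi^\theta_N$ and find the Markov chain in its singular numbers. Let $B$ be Haar distributed on $\mathrm{Mat}(N,\mathbb Z_p)$ and write $F(B)=\theta(\det B)$. For $X\in\mathrm{Mat}(n,\mathbb Z_p)$, padded with zeros to size $N$, put
$$\Phi_X(B)=F(B+X)\overline{F(B)},\qquad\varphi_N(X)=\frac{\mathbb E\,\Phi_X(B)}{\mathbb E|F(B)|^2}.$$

**Lemma 4.1.** For fixed $g\in\mathrm{GL}(n,\mathbb Z_p)$, as $N\to\infty$,
$$\chi_N^\theta(g)=\theta(\det g)^{-1}\varphi_N(g-1)+o(1).$$

*Proof.* Let $\iota_N$ be the indicator function of the invertible $N\times N$ matrices. Substituting $h=1-B$ gives
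$$\chi^\theta_N(g)=\theta(\det g)^{-1}\,\frac{\mathbb E[\Phi_{g-1}(B)\,\iota_N(1-B)]}{\mathbb E[\Phi_0(B)\,\iota_N(1-B)]}.$$
By (1), $\mathbb E\Phi_0$ has a finite positive limit. So it suffices to prove, for fixed $X$, that
$$\mathbb E[\Phi_X(B)\,\iota_N(1-B)]-(q)_N\,\mathbb E\,\Phi_X(B)\longrightarrow0.\tag{3}$$

Let $a$ be Haar distributed on $1_n\oplus\mathrm{GL}(N-n,\mathbb Z_p)$. As $aX=X$, we have $\Phi_X(a^{-1}B)=\Phi_X(B)$. So in (3) we may replace $\iota_N(1-B)$ by
$$W_N(B)=\mathbb E_a\,\iota_N(a-B).$$
This function takes values in $[0,1]$ and has mean $(q)_N$. Choose $\varepsilon>0$ with $s(1+\varepsilon)>-1$. By the Cauchy–Schwarz inequality and (1), $\mathbb E|\Phi_X|^{1+\varepsilon}$ is bounded in $N$. By Hölder's inequality, (3) follows once $\operatorname{Var}W_N\to0$.

This is a statement about matrices over $\mathbb F_p$. Put $\mu(Z)=\mathbb E_a\exp(2\pi i\operatorname{tr}(Za)/p)$. By Parseval's identity,
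$$\operatorname{Var}W_N=\sum_{0\ne Z\in\mathrm{Mat}(N,\mathbb F_p)}|\widehat{\iota}_N(Z)|^2\,|\mu(Z)|^2.$$
The weights $|\widehat\iota_N(Z)|^2$ depend only on the rank of $Z$ and have sum at most one. Hence
$$\operatorname{Var}W_N\le\max_{Z\ne0}\mathbb E|\mu(bZb')|^2,$$
where $b,b'$ are independent and uniform in $\mathrm{GL}(N,\mathbb F_p)$.

Let $Z^\circ$ denote the lower right corner of $Z$ of size $N-n$. Then $|\mu(Z)|=|\widehat\iota_{N-n}(Z^\circ)|/(q)_{N-n}$. There are at least $p^{N-n}-1$ matrices of size $N-n$ of any given nonzero rank. So Parseval's identity gives
$$|\mu(Z)|^2\le\frac1{(q)_\infty\,(p^{N-n}-1)}\qquad\text{if }Z^\circ\ne0.$$
Finally, a uniform invertible matrix sends a fixed nonzero vector to a uniform nonzero vector. Apply this first to a nonzero column of $Z$, and then to a nonzero row among the last $N-n$ rows of $bZ$. We get $\mathbb P\big((bZb')^\circ=0\big)\le2p^{n-N}$ for $Z\ne0$. Thus $\operatorname{Var}W_N\to0$. ∎

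Let $\psi$ be an additive character of $\mathbb Q_p$ with kernel $\mathbb Z_p$. For $Z\in\mathrm{Mat}(N,\mathbb Q_p/\mathbb Z_p)$, put $\widehat F(Z)=\mathbb E\big[F(B)\overline{\psi(\operatorname{tr}ZB)}\big]$. By Parseval's identity,
$$\varphi_N(X)=\mathbb E\,\psi(\operatorname{tr}\mathbf Z_NX),\qquad\text{where}\quad\mathbb P(\mathbf Z_N=Z)=\frac{|\widehat F(Z)|^2}{\mathbb E|F|^2}.\tag{4}$$
The law of $\mathbf Z_N$ is invariant under left and right multiplication by $\mathrm{GL}(N,\mathbb Z_p)$. Each orbit contains a unique matrix $\operatorname{diag}(p^{-k_1},\dots,p^{-k_N})$ with $k_1\ge\dots\ge k_N\ge0$. We call the $k_j$ the singular numbers, and write
$$x_i=\#\{j:k_j\ge i\},\qquad|\mathbf k|=\sum_jk_j=\sum_{i\ge1}x_i.$$

The orbit consists of the homomorphisms $\mathbb Z_p^N\to(\mathbb Q_p/\mathbb Z_p)^N$ with image isomorphic to $A=\bigoplus_j\mathbb Z/p^{k_j}$. Such a homomorphism is a surjection onto $A$ followed by an injection, uniquely up to $\operatorname{Aut}A$. There are $p^{N|\mathbf k|}(q)_N/(q)_{N-x_1}$ surjections and, by duality, equally many injections. Also $\#\operatorname{Aut}A=\prod_{i\ge1}p^{x_i^2}(q)_{x_i-x_{i+1}}$ by [Ma, II.1.6]. So the orbit has size
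$$q^{-2N|\mathbf k|}\,\frac{(q)_N^2}{(q)_{N-x_1}^2}\prod_{i\ge1}\frac{q^{x_i^2}}{(q)_{x_i-x_{i+1}}}.\tag{5}$$

Let $D_N^\theta(\mathbf k)$ be the value of $\widehat F$ at the diagonal matrix above. It is closely related to the Godement–Jacquet functional equation, but we compute it directly.

**Lemma 4.2.** If $c=0$, then
$$D^\theta_N(\mathbf k)=q^{(N+z)|\mathbf k|}\,\frac{(q)_{N-x_1}}{(q^{1+z})_N}\prod_{j=0}^{x_1-1}(1-q^{-z-j}).$$
If $c\ge1$, then $|D_N^\theta(\mathbf k)|^2=\kappa\, q^{(2N+s)|\mathbf k|}\,\mathbf 1(k_N\ge c)$, with $\kappa>0$ independent of $\mathbf k$.

*Proof.* We first show that, for $N\ge2$ and $k_1\ge1$,
$$D_N^\theta(\mathbf k)=q^{(N-1)k_1}\,D_1^\theta(k_1)\,D_{N-1}^{\theta|\cdot|_p}(k_2,\dots,k_N).\tag{6}$$
Write $B=\begin{pmatrix}\beta&y\\b&C\end{pmatrix}$ with $\beta$ a scalar, and integrate over the first column. Let $\Lambda$ be the intersection of $\mathbb Z_p^N$ with the $\mathbb Q_p$-span of the other columns. Almost surely it is a direct summand of rank $N-1$.

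Translating the first column by an element of $\Lambda$ preserves $\det B$. So the integral vanishes unless the first coordinate of every vector in $\Lambda$ is divisible by $p^{k_1}$. In that case $\Lambda$ reduces modulo $p$ to a coordinate hyperplane, so it is a graph over the last $N-1$ coordinates. The condition therefore says that $\det C\ne0$ and $y=tC$ for some row $t\in p^{k_1}\mathbb Z_p^{N-1}$.

For such $y$ we have $\det B=(\beta-tb)\det C$, and the integral over the first column equals $\theta(\det C)D_1^\theta(k_1)$. Given $C$, these $y$ form a set of volume $q^{(N-1)k_1}|\det C|_p$. Integrating over $C$ gives (6).

Let $c=0$. Summing over the sets $p^v\mathbb Z_p^\times$ gives, for $k\ge1$,
$$D_1^\theta(k)=(1-q)\sum_{v\ge k}q^{v(1+z)}-q^{k+(k-1)z}=q^{k(1+z)}\,\frac{1-q^{-z}}{1-q^{1+z}}.$$
Use (6) to remove the nonzero singular numbers one at a time. The $j$-th contributes
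$$q^{(N+z)k_j}\,\frac{1-q^{1-z-j}}{1-q^{z+j}}.$$
By (1), the remaining factor is $(q)_{N-x_1}/(q^{1+z+x_1})_{N-x_1}$. Multiplying these gives the stated formula.

Let $c\ge1$. The Gauss integral $\int_{\mathbb Z_p^\times}\theta(x)\overline{\psi(p^{-l}x)}\,dx$ vanishes for $l\ne c$ and has modulus $q^{c/2}$ for $l=c$. Hence
$$|D_1^\theta(k)|^2=q^{(k-c)(2+s)+c}\,\mathbf 1(k\ge c).$$
Also $D_m^\theta(0,\dots,0)=0$ for $m\ge1$, as one sees by multiplying a row by a unit on which $\theta$ is nontrivial. Twisting by $|\cdot|_p$ preserves $c$ and adds $2$ to $s$. So by (6), $D^\theta_N(\mathbf k)$ vanishes unless $k_N\ge c$, and in that case
$$|D_N^\theta(\mathbf k)|^2=\prod_{j=1}^Nq^{2(N-j)k_j+(k_j-c)(s+2j)+c}.\qquad∎$$

We can now exhibit the Markov chain. As in [As], only its initial law depends on $N$.

**Proposition 4.3.** The singular numbers of $\mathbf Z_N$ are almost surely at least $c$. The sequence $x_{c+1},x_{c+2},\dots$ is a Markov chain with kernel $\mathsf P^{(s)}$. Its initial law, on $\{0,\dots,N\}$, is
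$$\pi_{\theta,N}(x)=\begin{cases}\dfrac{(q)_N(q^{1+s})_N}{|(q^{1+z})_N|^2}\cdot\dfrac{q^x\,|(q^z)_x|^2}{(q)_x(q^{1+s})_x},&c=0,\\[3mm]\mathsf P^{(s)}(N,x),&c\ge1.\end{cases}$$

*Proof.* By telescoping, for every $l\ge1$,
$$\prod_{i\ge l}\mathsf P^{(s)}(x_i,x_{i+1})=(q)_{x_l}(q^{1+s})_{x_l}\prod_{i\ge l}\frac{q^{x_{i+1}^2+sx_{i+1}}}{(q)_{x_i-x_{i+1}}}.\tag{7}$$
By (1) and (4), the probability of $\mathbf k$ is the orbit size (5) multiplied by $|D_N^\theta(\mathbf k)|^2(q^{1+s})_N/(q)_N$.

Let $c=0$. We have $\prod_{j=0}^{x-1}|1-q^{-z-j}|^2=q^{x-x^2-sx}|(q^z)_x|^2$. So by Lemma 4.2 the probability of $\mathbf k$ equals
$$\frac{(q)_N(q^{1+s})_N}{|(q^{1+z})_N|^2}\;q^{x_1}|(q^z)_{x_1}|^2\prod_{i\ge1}\frac{q^{x_{i+1}^2+sx_{i+1}}}{(q)_{x_i-x_{i+1}}}.$$
By (7), this is $\pi_{\theta,N}(x_1)\prod_{i\ge1}\mathsf P^{(s)}(x_i,x_{i+1})$. The chain is almost surely absorbed at $0$, so summing over $x_2,x_3,\dots$ shows that $\pi_{\theta,N}$ is the law of $x_1$.

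Let $c\ge1$. The probability of $\mathbf k$ vanishes unless $x_1=\dots=x_c=N$. In that case, by Lemma 4.2 and (7), it is proportional to $\prod_{i\ge c}\mathsf P^{(s)}(x_i,x_{i+1})$. Both expressions have total mass one, so they are equal. ∎

*Proof of Theorem 1.7.* The formulae give $\pi_{\theta,N}\to\pi_\theta$ pointwise. For $c=0$, letting $N\to\infty$ in the identity $\sum_{x\le N}\pi_{\theta,N}(x)=1$ shows that $\pi_\theta$ has mass one, because the summands depend on $N$ only through a common factor.

Let $\nu_{\theta,N}$ be the law of the partition $\lambda=(k_j-c)_{j\le N}$ attached to $\mathbf Z_N$, so that $\lambda'_i=x_{c+i}$. By Proposition 4.3 and Scheffé's lemma, $\nu_{\theta,N}\to\nu_\theta$ in total variation.

It remains to average (4) over each orbit, which we do as in [BQ]. Given $\mathbf k$, the matrix $\mathbf Z_N$ is distributed as $a\operatorname{diag}(p^{-k_j})\,b$, with $a,b$ independent and Haar distributed on $\mathrm{GL}(N,\mathbb Z_p)$. For $X$ of size $n$,
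$$\operatorname{tr}\mathbf Z_NX=\sum_{j=1}^Np^{-k_j}\,b_jXa_j.$$
Here $a_j$ consists of the first $n$ entries of the $j$-th column of $a$, and $b_j$ of the first $n$ entries of the $j$-th row of $b$.

The first $n$ rows of $a$ are distributed as independent Haar rows conditioned to be linearly independent modulo $p$. This event has probability $(q)_N/(q)_{N-n}\to1$, and the same holds for the first $n$ columns of $b$. So we may take all $a_j,b_j$ independent and Haar distributed on $\mathbb Z_p^n$, at the cost of an error $o(1)$ which is uniform in $\mathbf k$. For such vectors,
$$\mathbb E\,\psi(p^{-k_j}b_jXa_j)=\mathbb P\big(Xa_j\equiv0\bmod p^{k_j}\big)=\phi_{\mathbb Z/p^{k_j}}(X).$$
Therefore
$$\varphi_N(X)=\sum_\lambda\nu_{\theta,N}(\lambda)\prod_{j=1}^N\phi_{\mathbb Z/p^{c+\lambda_j}}(X)+o(1)\longrightarrow\sum_\lambda\nu_\theta(\lambda)\,\phi_{M_{c+\lambda}}(X).$$
By Lemma 4.1,
$$\chi_N^\theta(g)\longrightarrow\theta(\det g)^{-1}\sum_\lambda\nu_\theta(\lambda)\,\chi_{c+\lambda}(g).$$
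The sum vanishes unless $g\equiv1\bmod p^c$, and in that case $\theta(\det g)=1$. The characters $\chi_{c+\lambda}$ are indecomposable and pairwise distinct by Corollary 1.6. ∎

## 5. Appendix: Modules with the same character

**Proposition 5.1.** We have $\phi_M=\phi_{M'}$ if and only if $M\sim M'$.

*Proof.* Suppose $M\sim M'$, with common ideal $I$. If some entry of $X$ lies outside $I$, both functions vanish at $X$. Otherwise, $XM^m$ is the sum of the images of $M$ under the columns of $X$. The isomorphism in Definition 1.2 maps each of these images onto its counterpart for $M'$. So $\phi_M(X)=\phi_{M'}(X)$.

Suppose now that $\phi_M=\phi_{M'}$. Matrices of size one give $I_M=I_{M'}=I$. Fix a finite set $F\subset I$, and put $W_F=\sum_{r\in F}rM$, a finite group. Let $w_1,\dots,w_m$ be independent and uniform in $M_F$. Let $\mathbf K$ be the kernel of the homomorphism
$$\mathbb Z^{F\times\{1,\dots,m\}}\to W_F,\qquad e_{r,j}\mapsto w_j(r).$$
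Define $W_F'$, $w_j'$ and $\mathbf K'$ from $M'$ in the same way.

Given vectors $a_1,\dots,a_n$ in the domain, put $X_{ij}=\sum_{r\in F}a_i(r,j)\,r$. The tuple of their images is uniform in $XM^m$, so
$$\mathbb P(a_1,\dots,a_n\in\mathbf K)=\phi_M(X).$$
Thus $\mathbb P(\mathbf K\supset H)=\mathbb P(\mathbf K'\supset H)$ for every subgroup $H$. Both random subgroups take finitely many values, so by Möbius inversion they have the same law.

For large $m$, the $w_j$ exhaust $M_F$ with probability greater than $1/2$, and likewise for $M'_F$. So there are exhausting tuples $(w_j)$ and $(w_j')$ with the same kernel. The assignment $w_j(r)\mapsto w'_j(r)$ then defines an isomorphism $W_F\to W'_F$ which maps $M_F$ onto $M_F'$.

Any isomorphism with this property restricts to one with the same property for each subset of $F$. These isomorphisms therefore form an inverse system of nonempty finite sets, and its limit is nonempty. An element of the limit is an isomorphism from $IM=\bigcup_FW_F$ onto $IM'$, as required in Definition 1.2. ∎
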